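\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{THEOREM}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\mH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\mS}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tcA}{\tilde{\mathcal A}}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\te}{\theta}
\newcommand{\sop}{\operatorname{supp}}
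\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Ma\~n\'e's conjecture in the smooth topology]
{Ma\~n\'e's conjecture in the $C^\infty$ topology for space-time
periodic Hamiltonians on the circle and for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Ma\~n\'e's conjecture in the $C^\infty$ topology for time
periodic Tonelli Hamiltonians on the circle and for autonomous ones on
every closed surface: after adding a potential from an open and dense
set, the Aubry set is a single hyperbolic periodic orbit or
equilibrium. On surfaces this was known in the $C^2$ topology
(\cite{CFR}, \cite{C}).
\end{abstract}
\maketitle

\section{Introduction}
Consider a closed connected manifold $M$ and a $C^\infty$ Hamiltonian
$H:T^*M\times\mS^1\to\R$, where $\mS^1=\R/\Z$. We make the following
assumptions.
\begin{description}
\item[Convexity] $H_{pp}>0$ at every point.
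\item[Superlinearity] $H(x,p,t)/|p|\to\infty$ as $|p|\to\infty$.
\item[Dimension] We are in one of two cases. In the periodic case (P),
$M$ is the circle and a \emph{potential} is a function $V(x,t)$ on
$M\times\mS^1$. In the autonomous case (A), $M$ is a surface,
orientable or not, $H$ does not depend on $t$, and a potential is a
function on $M$.
\item[Completeness] For each $C^2$ potential $V$, the flow of $H+V$ is
defined for all time.
\end{description}
Completeness holds if $|H_t|\le C(1+|H|)$, so it is automatic in case
(A). The model for case (P) is $H=\frac12(p+P)^2$, which leads to the
periodically forced Burgers equation.

There is exactly one constant $c(V)$ for which
\begin{equation}\label{HJ}
u_t+H(x,Du,t)+V=c(V)
\end{equation}
has periodic viscosity solutions. These solutions are governed by a
compact invariant set of the flow, the Aubry set (section
\ref{sec:prelim}). Many fine results, in any dimension, assume that
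this set consists of finitely many hyperbolic periodic orbits or
equilibria. Under that assumption one can describe the vanishing
viscosity limits (\cite{Be}, \cite{AIPS}, \cite{GS}), there are smooth
strict subsolutions (\cite{B1}, \cite{GS}), and in the time periodic
setting solutions of the Cauchy problem converge exponentially fast
\cite{SM}. For arbitrary Aubry sets the vanishing viscosity limit need
not even exist \cite{LTY}.

Ma\~n\'e proved that a $C^\infty$ generic potential has only one
minimizing measure, and conjectured that generically this measure is
carried by a periodic orbit or an equilibrium (\cite{M1}, \cite{M2}).
Contreras and Iturriaga \cite{CI} showed that such an orbit can be made
hyperbolic. The conjecture therefore asserts that the assumption above
is generic.

Progress has come in weak topologies. Figalli and Rifford \cite{FR}
closed Aubry sets by $C^1$ small potentials, and by $C^2$ small ones
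when a sufficiently regular critical subsolution exists. On surfaces,
Contreras, Figalli and Rifford \cite{CFR} proved that Aubry sets are
$C^2$ generically hyperbolic, and Contreras \cite{C} obtained the
conjecture in the $C^2$ topology. In case (P) and on $\T^2$ it is
classical that a periodic minimizer can be reached by changing the
cohomology class (\cite{Ma2}, \cite{Ba}), but the conjecture does not
allow this. The $C^\infty$ closing lemma for area preserving maps
\cite{AI} gives periodic orbits that need not be minimizing. To our
knowledge, in both cases the conjecture was open in the $C^k$ topology
for large $k$. One obstacle is a non-smooth invariant circle with
Diophantine rotation number. Neither KAM theory nor Mather's destruction
theorem \cite{Ma1} applies to it.

We prove the conjecture in cases (P) and (A), in the $C^\infty$ topology
and hence in every $C^k$ topology. The proof is by contradiction. If an
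open set of potentials has no minimizing closed orbit, then on a
smaller open set the rotation vector keeps a fixed irrational direction.
From this we obtain pairs of invariant measures whose projections to the
configuration space are much closer than their rotation vectors. Their
difference solves a kinetic equation, and we show that this forces the
Aubry set to be a $C^\infty$ torus. On such a torus an explicit
perturbation produces a periodic orbit. Several steps need low
dimension, and we make no claim in higher dimension.

\section{Preliminaries and statement of main result}
\label{sec:prelim}
We treat both cases at once. In case (A) put $Q=M$ and $\mH=H$, and call
every tangent vector \emph{admissible}. In case (P) put $Q=\T^2$,
$q=(x,t)$, $\xi=(p,e)$ and
\[\mH(q,\xi)=e+H(x,p,t),\]
and call a vector admissible if $\dot t=1$. Potentials are functions on
the surface $Q$, and the Lagrangian $L$ of $H$ is a function of
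admissible vectors. All bundle projections onto $Q$ are written $\pi$.
We identify $H^1(Q,\R)$ with a fixed space of smooth closed forms.

A \emph{closed measure} is a compactly supported probability $\mu$ on the
admissible vectors with $\int d\varphi(\dot q)\,d\mu=0$ for all
$\varphi\in C^1(Q)$. Its rotation vector $\rho(\mu)\in H_1(Q,\R)$ is
given by $\langle\eta,\rho(\mu)\rangle=\int\eta(\dot q)\,d\mu$. Mather's
functions
\[\beta_V(y)=\min_{\rho(\mu)=y}\int(L-V)\,d\mu,\qquad
\alpha_V(\eta)=\max_\mu\int(\eta(\dot q)-L+V)\,d\mu\]
are convex conjugates, and $c(V)=\alpha_V(0)$. In case (A), $\beta_V$ is
finite and superlinear. In case (P) this holds on the line
$\langle dt,y\rangle=1$, and $\beta_V=\infty$ elsewhere. A measure that
realizes $\alpha_V(\eta)$ is \emph{$\eta$-minimizing}, and for $\eta=0$
it is a \emph{Mather measure}. A class in $H_1(Q,\R)$ is \emph{rational}
if it is a real multiple of an integer class. In particular $0$ is
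rational.

For a curve $\ga:[a,b]\to Q$ with admissible velocity let
\[A_V(\ga)=\int_a^b\bigl(L(\ga,\dot\ga)-V(\ga)+c(V)\bigr).\]
A \emph{critical subsolution} is a continuous $u:Q\to\R$ with
$u(\ga(b))-u(\ga(a))\le A_V(\ga)$ for all such curves. A curve
\emph{calibrates} $u$ if equality holds on every compact subinterval.
The \emph{Aubry set} $\tcA(V)$ is formed by the velocities of the curves
$\ga:\R\to Q$ that calibrate all critical subsolutions, and
$\cA(V)=\pi\tcA(V)$. A \emph{minimal set} is a nonempty compact
invariant set in which every orbit is dense.

We use the following known facts. See \cite{Ma3}, \cite{M1}, \cite{Ca},
\cite{F}, \cite{CIS}, \cite{B2} for (a) and (b), \cite{CP}, \cite{B3} for
(c), and \cite{M1} for (d).
\begin{proposition}\label{known}
Let $V\in C^2(Q)$.
\begin{itemize}
\item[(a)] $\tcA(V)$ is nonempty, compact and invariant, and it is a
Lipschitz graph over $\cA(V)$. The Mather measures are the invariant
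probabilities on it. Critical subsolutions exist. Each of them is
differentiable at every $q\in\cA(V)$, with $\mH(q,du)+V=c(V)$ and
$\mH_\xi(q,du)\in\tcA(V)$ there.
\item[(b)] An $\eta$-minimizing measure is invariant and its support is
a bounded Lipschitz graph. The bounds are uniform for bounded $\eta$ and
for $V$ in a $C^2$ neighborhood of a given potential. In case (A) the
support has energy $H+V=\alpha_V(\eta)$.
\item[(c)] If $\tcA(V)$ is a minimal set, then any given neighborhood of
it contains the Aubry set of the Lagrangian $L-V'-\eta-G$, provided
$V'-V$, $\eta$ and $G$ are $C^2$ small. Here $G(q,\dot q)$ is supported
in a fixed compact set.
\item[(d)] The potentials with only one Mather measure are dense in
$C^\infty(Q)$.
\end{itemize}
\end{proposition}
Item (c) is the upper semicontinuity of the Ma\~n\'e set, which equals
the Aubry set when there is only one static class.

By a \emph{closed orbit} we mean a periodic orbit or an equilibrium. In
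case (A), hyperbolicity of a periodic orbit refers to its energy level.
Let $\cG^k$ be the set of $V\in C^k(Q)$ such that $\tcA(V)$ is one
hyperbolic closed orbit.
\begin{main}
In cases (P) and (A), $\cG^k$ is open and dense in $C^k(Q)$ for every
$2\le k\le\infty$.
\end{main}
The first consequence answers, in these cases, a second question of
Ma\~n\'e \cite{M1}. Its relation to the conjecture was observed by
Massart \cite{Ms}.
\begin{corollary}
For $V$ in a residual subset of $C^\infty(Q)$, the Aubry set of
$L-V-\eta$ is one hyperbolic closed orbit for all $\eta$ in an open and
dense subset of $H^1(Q,\R)$.
\end{corollary}
\begin{proof}
Apply THEOREM to $L-\eta$ for a countable dense set of $\eta$, and use
Lemma \ref{open} below.
\end{proof}
\begin{corollary}
Let $H=\frac12(p+P)^2$ with any fixed $P\in\R$. For $V$ in an open and
dense subset of $C^\infty(\T^2)$, equation \eqref{HJ} has, for each
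finite $k$, a $C^k$ subsolution that is strict outside one periodic
orbit. Moreover the constant $c_\ep$ for which
$\phi_t+\ep\phi_{xx}+\frac12(\phi_x+P)^2+V=c_\ep$ has a periodic solution
satisfies
\[c_\ep=c(V)-\bar\lam\ep+o(\ep),\]
where $\bar\lam>0$ is the positive Lyapunov exponent of the orbit.
\end{corollary}
\begin{proof}
For $V\in\cG^\infty$ the results of \cite{GS} apply. They give the
subsolution, and the expansion with $-\bar\lam$ equal to the average of
$\partial_{xx}\phi_0$ along the orbit, where $\phi_0$ is the vanishing
viscosity limit. Near the orbit the graph of $\partial_x\phi_0$ is the
stable manifold, and on it $\dot x=P+\partial_x\phi_0$. So that average is
the negative exponent.
\end{proof}
\begin{example}
Sometimes a potential can imitate a change of cohomology class exactly.
In case (P), suppose that $\tcA(V)$ is minimal and that $\cA(V)$ contains
no circle $t=\text{const}$. Take a smooth $\chi$, supported off $\cA(V)$,
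with $\int\chi(x,t)\,dx=1$ for all $t$, and solve $\varphi_x=1-\chi$ on
$\T^2$. Near $\cA(V)$ we have $dx=d\varphi-\varphi_t\,dt$. By Proposition
\ref{known}(c), the Lagrangians $L-V-s\,dx$ and $L-V+s\varphi_t$ have the
same Mather measures for small $s$. This device fails for invariant
circles and in case (A). Sections \ref{sec:almost} and \ref{sec:kinetic}
provide a substitute.
\end{example}

\section{Closed orbits}
\label{sec:closed}
The lemmas of this section are essentially known (compare \cite{CI},
\cite{CMP}). We prove them in the form we need.
\begin{lemma}\label{shrink}
Let $V$ be smooth, $\La\subset\tcA(V)$ a minimal set, and $W\ge0$ a
smooth function with zero set $\pi\La$. Then $\tcA(V-W)=\La$, and the
flow on $\La$ is unchanged. If $\La$ is a closed orbit and
$W\ge\de\dist(\cdot,\pi\La)^2$ for some $\de>0$, then $V-W\in\cG^\infty$.
\end{lemma}
\begin{proof}
Since $dW=0$ on $\pi\La$, the flow on $\La$ is unchanged. An invariant
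probability on $\La$ keeps its action, so $c(V-W)=c(V)$. A critical
subsolution for $V$ is then one for $V-W$. A curve that calibrates it
for $V-W$ also calibrates it for $V$ and lies in $\{W=0\}$. Hence
$\tcA(V-W)\subset\La$, and minimality gives equality.

Let $\La$ be an equilibrium, or a periodic orbit in case (P). The second
variation of $L-V$ along $\La$, with fixed ends, is nonnegative. So that
of $L-V+W$ on $[0,T]$ is at least $\de'\int_0^T|z|^2$ for some $\de'>0$.
If $\La$ were not hyperbolic for $V-W$, there would be a nonzero
quasiperiodic Jacobi field $z$. Cut it off on $[0,1]$ and $[T-1,T]$. The
second variation stays bounded as $T\to\infty$, while
$\int_0^T|z|^2\to\infty$. This is a contradiction.

For a periodic orbit in case (A), take coordinates $(x,t)$ on the
universal cover of a tubular neighborhood, with the orbit at $x=0$. By
Maupertuis' principle, nearby orbits of energy $c(V)$ are the extremals
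of
\[L^\circ(x,x',t)=\min_{\kappa>0}\kappa^{-1}\bigl(L-V+c(V)\bigr)
\bigl((x,t),\kappa(x',1)\bigr).\]
Near the orbit $L^\circ$ is smooth, periodic in $t$, and
$L^\circ_{x'x'}>0$. The curve $x=0$ minimizes it. Replacing $V$ by $V-W$
adds $W/\kappa+O(W^2)$ to $L^\circ$, so the same argument applies.
\end{proof}
\begin{lemma}\label{open}
If $V\in\cG^2$, the Aubry set of $L-V'-\eta$ is one hyperbolic closed
orbit whenever $V'-V$ and $\eta$ are $C^2$ small.
\end{lemma}
\begin{proof}
By Proposition \ref{known}(c) it is a nonempty invariant set in a small
neighborhood of $\tcA(V)$. In case (A) it lies in one energy level, close
to $c(V)$. The only such set is the hyperbolic continuation of $\tcA(V)$.
\end{proof}
Let $\cU$ be the interior, in $C^\infty(Q)$, of the set of potentials
whose Aubry set contains no closed orbit. By Lemmas \ref{shrink} and
\ref{open} and the density of $C^\infty$ in $C^k$, THEOREM follows once we
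show that $\cU$ is empty. \emph{From now on we assume that
$\cU\ne\emptyset$.}

Call a smooth potential \emph{reduced} if it has only one Mather measure
and its Aubry set is minimal. Reduced potentials are dense, by
Proposition \ref{known}(d) and Lemma \ref{shrink}.
\begin{lemma}\label{irrational}
Let $V\in\cU$.
\begin{itemize}
\item[(a)] No Mather measure of $V$ has a rational rotation vector.
\item[(b)] If $\tcA(V)$ is minimal and $\cA(V)$ has an interior point,
then $\cA(V)=Q$ and $Q$ is a torus.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Project a Mather measure $\mu$ and its flow to $Q$. We may assume
that $Q$ is oriented, because lifting to the orientation cover preserves
rationality and the absence of closed orbits. Take a short transversal
arc through a point of the support. The transverse measure $\sigma$ on it
has no atoms. So there is a recurrent point $y\in\sop\sigma$ that is not
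an end of a gap of $\sop\sigma$. Let $y_j\to y$ be returns of $y$. Close
the orbit from $y$ to $y_j$ with the subarc $[y_j,y]$, obtaining a loop
$\ga_j$. Other orbits meet $\ga_j$ only on that subarc, and always with
the same sign. The intersection number $[\ga_j]\cdot\rho(\mu)$ is
therefore $\pm\sigma([y_j,y])$. These numbers are nonzero and tend to
zero. For a rational class they would lie in a discrete group.

(b) By invariance of domain, the flow on $\cA(V)$ preserves the interior
and hence the boundary. By minimality the boundary is empty. So $Q$
carries a flow without closed orbits. Its Euler characteristic vanishes,
and Kneser's theorem excludes the Klein bottle.
\end{proof}

\section{Smooth solutions}
\label{sec:smooth}
\begin{proposition}\label{torus}
If $Q$ is a torus and $V\in\cU$, the equation $\mH(q,du)+V=c(V)$ has no
solution $u\in C^\infty(Q)$.
\end{proposition}
\begin{proof}
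Suppose that $u$ is a solution. Any $u'$ that is $C^\infty$ close to $u$
solves the equation for the potential $V'=c(V)-\mH(q,du')\in\cU$. The
invariant probabilities of the vector field $X_{u'}=\mH_\xi(q,du')$ give
Mather measures of $V'$, so $X_{u'}$ has no closed orbit. Thus $X_u$ has
a global closed transversal. The return map of $X_{u'}$ to it has an
irrational rotation number and is minimal by Denjoy's theorem. The
rotation number depends continuously on $u'$, so it is constant near $u$.
We show that it is not.

Take a small flow box, disjoint from the transversal, with coordinates
$(y,\tau)$ in which $X_u=\partial_\tau$. Evaluating at $(q,du)$, put
\[a=\mH_{\xi\xi}(dy,dy),\qquad b=\mH_{\xi\xi}(dy,d\tau),\qquad
\Upsilon=\partial_\tau\Bigl(\frac{a_y+b_\tau}a\Bigr).\]
In both cases $a>0$, because $dy\ne0$ and $dy(X_u)=0$.

We may assume that $\Upsilon(0,0)\ne0$. To see this let $u'=u+sy^3/6$
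near the origin, and $I(\tau)=\int_0^\tau a(0,\cdot)$. Then
$dy(X_{u'})=\frac s2ay^2+O(y^4)$ and $d\tau(X_{u'})=1+O(y^2)$. So $X_{u'}$
has flow box coordinates
\[y'=y-\tfrac s2I(\tau)y^2+O(y^3),\qquad\tau'=\tau+O(y^2).\]
The new coefficients are $a'=(1-2sIy)a+O(y^2)$ and $b'=b+O(y)$. Hence
$\Upsilon'=\Upsilon-2sa$ at the origin, and we can replace $u$ by $u'$
with a small $s$.

Now $a(0,\cdot)$ and $(a_y+b_\tau)(0,\cdot)$ are linearly independent.
Choose test functions $\varphi_1(\tau),\varphi_2(\tau)$ such that the
$2\times2$ matrix of their integrals against $a(y,\cdot)$ and
$(a_y+b_\tau)(y,\cdot)$ is invertible for $y$ near $0$. Let $\chi(y)\ge0$
be a nonzero test function supported there. There is
$\varphi=c_1(y)\varphi_1(\tau)+c_2(y)\varphi_2(\tau)$, compactly supported
in the box, with
\[\int a\varphi\,d\tau=0,\qquad\int(a_y+b_\tau)\varphi\,d\tau=-\chi.\]
The derivative at $s=0$ of the holonomy of $X_{u+s\varphi}$ across the box
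is
\[\int(a\varphi_y+b\varphi_\tau)\,d\tau
=\partial_y\int a\varphi\,d\tau-\int(a_y+b_\tau)\varphi\,d\tau=\chi.\]
With a suitable orientation, the lifted return maps $F_s$ thus have
$\partial_sF_s|_{s=0}\ge0$, with strict inequality on an open set. By
minimality there is $N$ with $\partial_sF_s^N|_{s=0}>0$ everywhere. So
$F^N_s>F^N_0$ for small $s>0$. Since the rotation number of $F_0^N$ is
irrational, that of $F_s^N$ is strictly larger (\cite{KH}, Section 11.1).
\end{proof}

\section{Reduction to a fixed direction of rotation}
\label{sec:locking}
\begin{proposition}\label{lock}
There are a reduced potential $V_0$, with Mather measure $\mu_0$, and a
neighborhood $\cV\subset\cU$ of $V_0$ such that
$\rho(\mu)\in\R\rho(\mu_0)$ for every Mather measure $\mu$ of every
$V\in\cV$.
\end{proposition}
Outside the torus we code the Aubry sets by interval exchanges \cite{K}
and minimize their complexity. This plays the role of the creation of
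saddle connections in Peixoto's argument \cite{P}.
\begin{proof}
For a convex open $\cV\subset\cU$, let $\cZ(\cV)$ be the space of pairs
$(V,\mu)$ with $V\in\cV$ and $\mu$ a Mather measure of $V$. The set of
Mather measures is compact, convex and upper semicontinuous in $V$. So
$\cZ(\cV)$ is connected. If $Q$ is a torus, the direction of $\rho(\mu)$
is a continuous map from $\cZ(\cV)$ to a circle. It omits a dense set by
Lemma \ref{irrational}(a), so it is constant. Assume now that $Q$ is not
a torus.

\emph{Coding.} Take a reduced $V_1\in\cU$. By Lemma \ref{irrational}(b),
$\cA(V_1)$ contains no transversal arc. Choose a short closed transversal
arc $\Sigma$ that meets $\cA(V_1)$ and has its ends outside $\cA(V_1)$.
Then $K=\Sigma\cap\cA(V_1)$ is compact and totally disconnected. Every
orbit of $\cA(V_1)$ meets it, the return time is continuous, and the
return map $R$ is a homeomorphism of $K$.

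By Proposition \ref{known}(c), for $V$ near $V_1$ every orbit of $\cA(V)$
meets $\Sigma$, and its return arcs are $C^1$ close to return arcs of
$\cA(V_1)$. Each return arc of $\cA(V_1)$ is the core of a thin rectangle
with two opposite sides in $\Sigma$. The nearby return arcs of $\cA(V)$
cross this rectangle and are pairwise disjoint. So the return map $R_V$
is monotone on them, with a sign that depends only on the rectangle.

Cover $K$ by the interiors of disjoint short closed arcs $I_1,\dots,I_m$
with ends outside $K$. Since $R$ is locally monotone and $R^{-1}$ is
uniformly continuous, each $R(K\cap I_i)$ is an order interval of $K$.
These sets therefore lie in the interiors of disjoint arcs $I_i'$. For
$V$ in a convex open neighborhood $\cV_1\subset\cU$ of $V_1$ we get:
\begin{itemize}
\item $\cA(V)\cap\Sigma$ lies in the union of the interiors of the $I_i$;
\item $R_V$ maps $\cA(V)\cap I_i$ monotonically into $I_i'$, with a sign
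independent of $V$;
\item the return arcs from $I_i$, closed along $\Sigma$, have a fixed
homology class $h_i$.
\end{itemize}
Let $(V,\mu)\in\cZ(\cV_1)$, let $\sigma$ be the transverse measure of
$\mu$ on $\Sigma$ normalized to mass one, and put $\lam_i=\sigma(I_i)$.
The vector $\lam$ depends continuously on $(V,\mu)$, and $\rho(\mu)$ is a
positive multiple of $\sum\lam_ih_i$. The measure $\sigma$ has no atoms.
Up to null sets, its distribution function conjugates $R_V$ to an
exchange $T_\lam$ of intervals of lengths $\lam_i$, possibly with flips.
The permutation and the flips do not depend on $(V,\mu)$.

\emph{Complexity.} Let $\cL_n(\mu)$ be the set of words
$i_0\dots i_{n-1}$ for which some $y\in\sop\sigma$ has $R_V^jy\in I_{i_j}$
for $0\le j<n$. These conditions on $y$ are relatively open. So
$\cL_n(\mu)$ is also the set of words whose cylinder for $T_\lam$ has
positive length. Lengths of cylinders are continuous in $\lam$, hence
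\begin{equation}\label{lsc}
\cL_n(\mu)\subset\cL_n(\mu')\quad\text{for $(V',\mu')$ near $(V,\mu)$.}
\end{equation}
If $\tcA(V)$ is minimal, Proposition \ref{known}(c) gives
\begin{equation}\label{usc}
\cL_n(\mu')\subset\cL_n(\mu)\quad\text{for $V'$ near $V$.}
\end{equation}
In both statements the neighborhood depends on $n$.

Regard $T_\lam$ as an injective map on $(0,1)\setminus D$, where $D$ is the
finite set of division points. Let $D_n$ be the set of points that reach
$D$ in exactly $n$ steps. Cylinders are open intervals, so those of length
$n$ are the components of the complement of $D_0\cup\dots\cup D_{n-1}$.
Thus
\[s_n(\mu):=\#\cL_{n+1}(\mu)-\#\cL_n(\mu)=\#D_n.\]
As $T_\lam$ injects $D_{n+1}$ into $D_n$, the sequence $s_n(\mu)$ is
nonincreasing. Its final value is the integer
\[s(\mu)=\lim_n\#\cL_n(\mu)/n=\inf_n\#\cL_n(\mu)/n.\]

\emph{Choice of $V_0$.} Let $s_*$ be the least value of $s$ on
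$\cZ(\cV_1)$, attained at $(V_2,\mu_2)$. Replacing $\mu_2$ by an
invariant measure on a minimal subset of its support does not increase
$s$. By Lemma \ref{shrink} we may then assume that $\tcA(V_2)$ is
minimal. Use \eqref{usc} with an $n$ such that
$\#\cL_n(\mu_2)<n(s_*+1)$. It shows that $s(\mu)=s_*$ for all Mather
measures of all potentials near $V_2$. Among these potentials choose a
reduced one $V_0$, and take $n_0$ with $s_{n_0}(\mu_0)=s_*$.

Since $\mu_0$ is the only Mather measure of $V_0$, \eqref{lsc} and
\eqref{usc} give a convex open neighborhood $\cV\subset\cV_1$ of $V_0$
such that $\cL_n(\mu)=\cL_n(\mu_0)$ on $\cZ(\cV)$ for $n\le n_0+1$. For
$n\ge n_0$ we get $s_*\le s_n(\mu)\le s_{n_0}(\mu)=s_*$. So $\#\cL_n$ is
constant on $\cZ(\cV)$ for every $n$. By \eqref{lsc} the set $\cL_n$ is
locally constant, and by connectedness it is constant.

Therefore, for each $(V,\mu)\in\cZ(\cV)$, the coding of $\sigma$ is an
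invariant probability on the subshift of itineraries of
$\cA(V_0)\cap\Sigma$. This subshift is uniquely ergodic, being a
continuous factor of the uniquely ergodic map $R_{V_0}$. Hence $\lam$ is
constant on $\cZ(\cV)$, and so is the direction of $\rho(\mu)$.
\end{proof}
We fix $V_0$ and $\cV$, and write $\La=\tcA(V_0)$, $\rho_0=\rho(\mu_0)$. We
also fix an integer $k\ge46$ such that $\cV$ contains all smooth
potentials that are $C^k$ close to $V_0$.

\section{Almost minimizing measures}
\label{sec:almost}
We first find loops whose action is much smaller than their homological
distance from the line $\R\rho_0$.
\begin{lemma}\label{loops}
For a sequence of numbers $r\to0$ there are admissible closed curves
$\ga_r$, of period $S_r$ and homology class $h_r$, such that
$h_r/S_r\to\rho_0$ and
\[A_{V_0}(\ga_r)\le Cr^2,\qquad|h_r|\le C/r,\qquad
\dist(h_r,\R\rho_0)\ge r^{3/2}.\]
\end{lemma}
\begin{proof}
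Let $\ga$ be a projected orbit of $\La$ and $\Sigma$ a transversal arc
through one of its points. In case (P) take $\Sigma\subset\{t=0\}$. By
minimality, $\ga$ meets $\Sigma$ along a sequence of times with
consecutive differences in $[1,C]$. Let $r=2^{-n}$. Among the first
$2^n+1$ of these points, two are at distance at most $Cr$. After a shift
of the parameter they are $q=\ga(0)$ and $q'=\ga(S_r)$, with
$1\le S_r\le C/r$.

Deform $\ga$ on $[S_r-1,S_r+1]$, by $O(r)$ in the $C^1$ norm and with
fixed ends, so that it passes through $q$ at time $S_r$. As $\ga$ is an
extremal, the action changes by $O(r^2)$. The deformed curve on
$[0,S_r+1]$ is a loop $\ga_r$ followed by a curve $\ga'$ from $q$ to
$\ga(S_r+1)$. For a critical subsolution $u$,
\[A_{V_0}(\ga_r)+A_{V_0}(\ga')=u(\ga(S_r+1))-u(q)+O(r^2)
\le A_{V_0}(\ga')+O(r^2).\]
This gives the first bound, and the second is clear. There is no closed
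orbit in $\La$, so $S_r\to\infty$. Unique ergodicity gives
$h_r/S_r\to\rho_0\ne0$.

Suppose that the third bound fails for all large $n$. Then
$|h_r\wedge h_{r/2}|\le Cr^{1/2}$. These are integer classes, so the
product vanishes for small $r$. The $h_r$ then lie on one rational line,
which contains $\rho_0$. This contradicts Lemma \ref{irrational}(a).
\end{proof}
To compare different potentials we need a common phase space. Let $\cS$ be
the bundle of half-lines spanned by nonzero admissible vectors. For
$V\in\cU$ the fibers of the level $\{\mH+V=c(V)\}$ are convex curves of
nonzero curvature. In case (A) this uses that $L(q,0)-V(q)+c(V)>0$, which
holds because $\tcA(V)$ contains no equilibrium. The map
$\xi\mapsto\R_+\mH_\xi(q,\xi)$ is thus a diffeomorphism from the level onto
$\cS$. It takes the Hamiltonian vector field to a vector field $Z_V$ on
$\cS$. Let $(x,t)$ be any local coordinates on $Q$, and let $v=dx/dt$ be
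the slope on the part of $\cS$ where $dt>0$. Then
\begin{equation}\label{Z}
Z_V=\kappa_V(\partial_t+v\partial_x)+F_V\partial_v .
\end{equation}
Here $\kappa_V>0$ is a fixed smooth function of $(q,v,c(V)-V(q))$, and
$F_V$ is a fixed smooth function of these variables and $dV(q)$. In
particular, \emph{derivatives in $v$ cost no derivatives of $V$}. We
regard $\La$ as a subset of $\cS$.
\begin{proposition}\label{nu}
For a sequence $r\to0$ there are smooth potentials $V_r$ tending to $V_0$
in $C^{k+1}$, and $Z_{V_r}$-invariant signed measures $\nu_r$ on a fixed
compact subset of $\cS$, such that
\begin{itemize}
\item[(a)] $\sop\nu_r$ lies in the union of two graphs over subsets of
$Q$, with Lipschitz constants independent of $r$;
\item[(b)] $|\nu_r|(\cS)\le Cr^{-5/2}$, and
$|\nu_r|(\cS\setminus O)\le C_Or^{1/2}$ for each neighborhood $O$ of $\La$;
\item[(c)] $\|\pi_*\nu_r\|_{H^{-k}(Q)}\le Cr^{1/4}$;
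\item[(d)] $|\rho(\nu_r)|\ge1$, where
$\langle\eta,\rho(\nu_r)\rangle=\int\eta(d\pi\,Z_{V_r})\,d\nu_r$.
\end{itemize}
\end{proposition}
\begin{proof}
Take $r$ and $h=h_r$ from Lemma \ref{loops}, and set
\[\Phi(V)=\inf_{T>0}T\bigl(\beta_V(h/T)+c(V)\bigr).\]
Then $\Phi\ge0$ and $\Phi(V_0)\le Cr^2$. We claim that for $V$ near $V_0$
the function $\Phi$ is continuous, and that
\begin{equation}\label{attain}
\Phi(V)=T\int(L-V+c(V))\,d\mu',\qquad T\rho(\mu')=h,\qquad T\le C/r,
\end{equation}
where $\mu'$ is $\eta$-minimizing for a bounded $\eta$ and defines a
$Z_V$-invariant measure.

In case (P) only $T=S_r$ gives a finite value. We take $\mu'$ realizing
$\beta_V(h/T)$, and $h/T$ is bounded. In case (A), with $y=h/T$, the
quantity to minimize is $|h|(\beta_V(y)+c(V))/|y|$. By Lemma
\ref{irrational}(a), $\beta_{V_0}(0)+c(V_0)>0$. So the quotient tends to
infinity as $|y|\to0$ or $\infty$, uniformly for $V$ near $V_0$. The
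minimum is thus attained at some $y$ with $C^{-1}\le|y|\le C$, and $\Phi$
is continuous. Let $\mu'$ realize $\beta_V(y)$. On the line $\R h$ the
linear function $sh\mapsto s\Phi(V)$ supports $\beta_V+c(V)$ at $y$.
Extend it to a supporting linear function $\eta$ on $H_1(Q,\R)$. Then
$\alpha_V(\eta)=c(V)$, so $\eta$ is bounded, and $\mu'$ is
$\eta$-minimizing. By Proposition \ref{known}(b) its energy is $c(V)$.
This proves the claim.

We now penalize, as in Ekeland's principle \cite{E}. Fix a metric on $Q$
and define the Sobolev norms by powers of $1-\Delta$. Let $E$ be spanned by
the eigenfunctions of $1-\Delta$ with eigenvalue at most $r^{-1/8}$. The
Sobolev embedding gives
\begin{align}
\|U\|_{C^{k+1}}&\le Cr^{-3/16}\|U\|_{H^k}&&\text{for }U\in E,\label{low}\\
\|U\|_{C^0}&\le Cr^{(k-2)/16}\|U\|_{H^k}\le Cr^{11/4}\|U\|_{H^k}
&&\text{for }U\perp E.\label{high}
\end{align}
Let $V_r$ minimize
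\[\Phi(V)+r^{7/4}\|V-V_0\|_{H^k}\]
on the compact ball $\{V\in V_0+E:\|V-V_0\|_{H^k}\le r^{1/5}\}$. By
\eqref{low} these balls shrink to $V_0$ in $C^{k+1}$, so they lie in $\cV$
for small $r$. Comparison with $V_0$ gives $\Phi(V_r)\le Cr^2$ and
$\|V_r-V_0\|_{H^k}\le Cr^{1/4}$. So $V_r$ is interior to the ball.

Take $T$ and $\mu'$ as in \eqref{attain} for $V_r$. For every $V$ we have
$\Phi(V)\le T\int(L-V+c(V))\,d\mu'$, with equality at $V_r$. Hence the
convex function
\[V\mapsto Tc(V)-T\int V\,d\mu'+r^{7/4}\|V-V_0\|_{H^k}\]
on $V_0+E$ has a minimum at $V_r$. The subgradients of $c$ at $V_r$ are the
functionals $U\mapsto\int U\,d\mu$ with $\mu$ a Mather measure of $V_r$. So
one such measure $\mu$ satisfies
\[\Bigl|T\int U\,d(\mu'-\mu)\Bigr|\le r^{7/4}\|U\|_{H^k}
\quad\text{for all }U\in E.\]
For $U\perp E$ the same bound holds up to a constant, by \eqref{high} and
$T\le C/r$. Define
\[\nu_r=r^{-3/2}\,T(\mu'-\mu),\]
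as a measure on $\cS$. We have proved (c) and the first part of (b).
Proposition \ref{known}(b) gives (a). By Proposition \ref{lock},
$T\rho(\mu)\in\R\rho_0$, so (d) follows from Lemma \ref{loops}.

It remains to bound the mass outside $O$. The measures $\mu,\mu'$ live in
a fixed compact set of nonzero vectors. Choose a smooth compactly
supported $G\ge0$ that vanishes near $\tcA(V_0)$ and is at least $1$ at the
vectors of that set with direction outside $O$. By Proposition
\ref{known}(c) there is $s>0$ such that, for small $r$, $G$ vanishes on
the Aubry set of $L-V_r-sG$. The critical value of this Lagrangian is then
at most $c(V_r)$. So every closed measure $\mu''$ satisfies
\[s\int G\,d\mu''\le\int(L-V_r+c(V_r))\,d\mu''.\]
The right side is $0$ for $\mu$, and at most $Cr^2/T$ for $\mu'$. This
completes (b).
\end{proof}

\section{Regularity of the Aubry set}
\label{sec:kinetic}
We normalize the measures $\nu_r$ so that they converge to a nonzero
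distribution, and then show that its support is smooth.

Cover $\pi\La$ by the interiors of finitely many closed coordinate discs
$D_i$. Choose the coordinates $(x,t)$ so that $\La$ has $dt>0$ and
$|v|<\frac12$ over $D_i$, and so that the box $B_i=D_i\times[-1,1]$ lies in
$\cS$. Take smooth $\chi_i$, supported in the interior of $D_i$, with
$\sum\chi_i=1$ near $\pi\La$. Take $\psi\in C_c^\infty(-1,1)$ equal to $1$
on $[-\frac12,\frac12]$, and put $\te_i=\chi_i(q)\psi(v)$. Near $\La$ we have
$\te_i=\chi_i$ and $\sum\te_i=1$.

We view each $D_i$ inside $\R^2/2\pi\Z^2$. For a distribution $\sigma$
supported in its interior, $\hat\sigma(\zeta)$, $\zeta\in\Z^2$, are the
Fourier coefficients. Write $\langle z\rangle=(1+|z|^2)^{1/2}$ and
$e_l(v)=e^{\mathrm ilv}$. In one box, dropping the index $i$, define
\[\cR_Vg=Z_V(\te g/\kappa_V)\qquad\text{for }g\in C^\infty(\R).\]

The next lemma says that a velocity average gains a full derivative
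modulo the spatial density. Its proof is the division by the symbol that
is familiar from averaging lemmas \cite{GLPS}. It is akin to the
ellipticity of the X-ray transform on surfaces (see \cite{GuS}).
\begin{lemma}\label{gain}
Let $f$ be a $Z_V$-invariant distribution on $\cS$ and $d\ge2$ an integer.
For smooth $g$ and $\zeta\ne0$,
\[\bigl|\widehat{\pi_*(\te gf)}(\zeta)\bigr|\le
C_d\|g\|_{C^{d+1}[-2,2]}\Bigl(\bigl|\widehat{\pi_*(\te f)}(\zeta)\bigr|
+\frac1{|\zeta|}\sum_{l\in\Z}\langle l\rangle^{-d}
\bigl|\widehat{\pi_*((\cR_Ve_l)f)}(\zeta)\bigr|\Bigr).\]
\end{lemma}
\begin{proof}
Let $\varphi=e^{-\mathrm i(\zeta_1x+\zeta_2t)}$. Test the invariance of $f$
on $\varphi\te g/\kappa_V$. By \eqref{Z},
\begin{equation}\label{kin}
\mathrm i\,f\bigl(\varphi\te(\zeta_2+v\zeta_1)g\bigr)=f(\varphi\,\cR_Vg).
\end{equation}
On $[-\frac32,\frac32]$ we can write
\[g(v)=g_0+\frac{\zeta_2+v\zeta_1}{|\zeta|}\,g_1(v),\]
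with a constant $g_0$ and
$|g_0|+\|g_1\|_{C^d}\le C_d\|g\|_{C^{d+1}[-2,2]}$. Indeed, take $g_0=0$ if
$|\zeta_2|\ge2|\zeta_1|$, and $g_0=g(-\zeta_2/\zeta_1)$ otherwise. Cut $g_1$
off outside $[-1,1]$ and expand it in the functions $e_l$. The coefficients
are at most $C_d\langle l\rangle^{-d}\|g_1\|_{C^d}$. Now apply \eqref{kin}
to each $e_l$.
\end{proof}
For the $\nu_r$, the right side of this estimate involves all the averages
$\pi_*(G\nu_r)$. The graph property reduces them to finitely many moments.
Put
\[\ell=r^{1/(8k)},\qquad J=24k+1,\qquad m=2J+k.\]
For a measure $\sigma$ on $Q$, let $|\sigma|_\ell$ be the norm dual to
\[\|\varphi\|_\ell=
\Bigl(\sum_{j\le k}\ell^{2j}\|\nabla^j\varphi\|^2_{L^2}\Bigr)^{1/2}.\]
Uniformly in $\ell\in(0,1]$ we have
\begin{equation}\label{norms}
|\sigma|_\ell\le C\ell^{-k}\|\sigma\|_{H^{-k}},\quad
|\sigma|_\ell\le C\ell^{-1}|\sigma|(Q),\quad
|a\sigma|_\ell\le C\max_{j\le k}\ell^j\|\nabla^ja\|_{C^0}\,|\sigma|_\ell.
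\end{equation}
If $\sop\sigma\subset\sop\chi_i$, then $|\sigma|_\ell^2$ is uniformly
equivalent to
$\sum_\zeta\langle\ell\zeta\rangle^{-2k}|\hat\sigma(\zeta)|^2$.

For a function $G$ on $\cS$, let $\|G\|_*$ be its supremum on the compact
set of Proposition \ref{nu}, plus the suprema on the boxes $B_i$ of
\[|\partial_q^\alpha\partial_v^jG|,\qquad|\alpha|\le k,\quad|\alpha|+j\le m.\]
Only $k$ derivatives in $q$ occur. So \eqref{Z} and the convergence
$V_r\to V_0$ in $C^{k+1}$ give, for fixed $\eta$ and fixed smooth $\Theta$,
\begin{equation}\label{star}
\|\cR_{V_r}e_l\|_*\le C\langle l\rangle^{m+1},\quad
\|\eta(d\pi\,Z_{V_r})\|_*\le C,\quad
\|(Z_{V_r}-Z_{V_0})\Theta\|_*\to0.
\end{equation}
Define
\[N_r=\sum_i\sum_{0\le j<2J}|\pi_*(\te_iv^j\nu_r)|_\ell.\]
\begin{lemma}\label{moments}
$\liminf N_r>0$, and for small $r$ and all smooth $G$,
\[|\pi_*(G\nu_r)|_\ell\le C\|G\|_*N_r.\]
\end{lemma}
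\begin{proof}
By Proposition \ref{nu}(b) and \eqref{norms}, the function
$(1-\sum\te_i)G$ contributes at most $C\ell^{-1}r^{1/2}\|G\|_*$.

In $B_i$ the support of $\nu_r$ lies on the graphs of two uniformly
Lipschitz functions $w,w'$ with values in $[-1,1]$. Extend them to the
whole chart and mollify at scale $\ell$. This gives $w_\ell,w'_\ell$ within
$C\ell$ of $w,w'$, whose derivatives of order $j$ are $O(\ell^{-j})$. Let
\[P(q,v)=\sum_{j<2J}a_j(q)v^j\]
be the Hermite interpolation polynomial of $G(q,\cdot)$ at the nodes
$w_\ell(q)$ and $w'_\ell(q)$, each repeated $J$ times. The nodes may
coincide. In Newton's form of $P$, the divided difference of order $j$ is
$1/j!$ times an average of $\partial_v^jG(q,\cdot)$ over convex
combinations of the nodes. Hence
\[|\partial^\alpha a_j|\le C\ell^{-|\alpha|}\|G\|_*\quad(|\alpha|\le k),
\qquad|G-P|\le C\|G\|_*|v-w_\ell|^J|v-w'_\ell|^J.\]
So $|G-P|\le C\|G\|_*\ell^J$ on $\sop\nu_r\cap B_i$. By \eqref{norms},
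\[|\pi_*(\te_iG\nu_r)|_\ell\le C\|G\|_*\bigl(N_r+\ell^{J-1}r^{-5/2}\bigr).\]
Since $\ell^{J-1}=r^3$, summing gives
$|\pi_*(G\nu_r)|_\ell\le C\|G\|_*(N_r+o(1))$.

Take $G=\eta(d\pi\,Z_{V_r})$, with $\eta$ in a basis of $H^1(Q,\R)$, and
test against $\varphi=1$. Proposition \ref{nu}(d) yields
$1\le C(N_r+o(1))$. Both assertions follow.
\end{proof}
\begin{lemma}\label{limit}
There is a nonzero $Z_{V_0}$-invariant distribution $f$, supported in $\La$,
such that $\pi_*f=0$ and $\|\pi_*(Gf)\|_{L^2}\le C\|G\|_*$ for all smooth
$G$.
\end{lemma}
\begin{proof}
By Lemma \ref{moments}, $|\nu_r(G)|\le C\|G\|_*N_r$. So a subsequence of
$\nu_r/N_r$ converges to a distribution $f$. As
$\|\varphi\|_\ell\to\|\varphi\|_{L^2}$, it satisfies the stated bound. It is
supported in $\La$ by Proposition \ref{nu}(b), and $\pi_*f=0$ by
Proposition \ref{nu}(c). It is invariant because, by \eqref{star},
\[\nu_r(Z_{V_0}\Theta)=\nu_r\bigl((Z_{V_0}-Z_{V_r})\Theta\bigr)=o(N_r).\]

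We show that $f\ne0$. Since $\te_i=\chi_i$ near $\La$, Proposition
\ref{nu} and \eqref{norms} give
\[|\pi_*(\te_i\nu_r)|_\ell\le C\ell^{-k}r^{1/4}+C\ell^{-1}r^{1/2}\to0.\]
Apply Lemma \ref{gain} to $\nu_r$ with $g=v^j$, $j<2J$, and $d=m+3$. Using
Lemma \ref{moments} and \eqref{star} we get, for every $R\ge1$,
\[\Bigl(\sum_{|\zeta|>R}\langle\ell\zeta\rangle^{-2k}
\bigl|\widehat{\pi_*(\te_iv^j\nu_r)}(\zeta)\bigr|^2\Bigr)^{1/2}
\le o(1)+\frac CRN_r,\]
with $C$ independent of $r$ and $R$. Fix $R$ large. Then the finitely many
coefficients with $|\zeta|\le R$ account for a fixed positive fraction of
$N_r$. So one of the corresponding coefficients of $\pi_*(\te_iv^jf)$ is
not zero.
\end{proof}
\begin{lemma}\label{averages}
$\pi_*(Gf)\in C^\infty(Q)$ for every smooth $G$.
\end{lemma}
\begin{proof}
We prove by induction on $s$ that $\|\pi_*(Gf)\|_{H^s}\le C\|G\|_{C^d}$ for
some $d=d(s)$. Lemma \ref{limit} is the case $s=0$. Assume the bound for
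$s$. As $V_0$ is smooth,
$\|\pi_*((\cR_{V_0}e_l)f)\|_{H^s}\le C\langle l\rangle^{d+1}$. Also
$\pi_*(\te_if)=\chi_i\pi_*f=0$. Lemma \ref{gain}, with exponent $d+3$, gives
\[\|\pi_*(\te_ie_lf)\|_{H^{s+1}}\le C\langle l\rangle^{d+4}.\]
On $B_i$ write $G=\sum_lG_l(q)e_l(v)$, with
$\|G_l\|_{C^{s+1}}\le C\langle l\rangle^{-d-6}\|G\|_{C^{d+s+7}}$. Summing
over $l$ and $i$ gives the bound for $s+1$.
\end{proof}
\begin{proposition}\label{smooth}
$Q$ is a torus and $\mH(q,du)+V_0=c(V_0)$ has a solution
$u\in C^\infty(Q)$.
\end{proposition}
\begin{proof}
By the proof of Lemma \ref{limit} there is a box in which the smooth
functions $M_j=\pi_*(\te v^jf)$ do not all vanish. They are supported in
$\pi\La$. In this box $\La$ lies on the graph of a Lipschitz function $w$,
which we extend to the whole disc. Put
\[P_j(q,y)=\sum_{i=0}^j\binom jiM_i(q)(-y)^{j-i},\qquad\text{so that}\quad
\partial_yP_{j+1}=-(j+1)P_j.\]
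Fix $q_0$ inside the disc, and let
$\varphi_\de=\de^{-2}\varphi((q-q_0)/\de)$ be a compactly supported
mollifier. Then
\[P_j(q_0,w(q_0))=\lim_{\de\to0}f\bigl(\te\varphi_\de\,(v-w(q_0))^j\bigr).\]
On the support of $\te\varphi_\de f$ we have $|v-w(q_0)|\le C\de$. So we may
multiply the test function by $\psi((v-w(q_0))/(4C\de))$. Its $C^m$ norm is
then $O(\de^{j-2-m})$, and $f$ has order at most $m$. Therefore
$P_j(q,w(q))\equiv0$ for $j>m+2$.

For the first $j$ with $M_j\not\equiv0$ we have $P_j=M_j$. So there is a
largest $j$ such that $P_j(q_0,w(q_0))\ne0$ for some $q_0$. Some $M_i$ is
nonzero near $q_0$, hence $q_0$ is interior to $\pi\La$. Moreover
\[P_{j+1}(q,w(q))\equiv0,\qquad\partial_yP_{j+1}(q_0,w(q_0))\ne0.\]
By the implicit function theorem, $w$ is $C^\infty$ near $q_0$.

By Lemma \ref{irrational}(b), $\pi\La=Q$ and $Q$ is a torus. The set of
points near which $\La$ is a smooth surface is open, invariant and
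nonempty. By minimality it is all of $\La$. A smooth surface that is a
Lipschitz graph is transversal to the fibers, so $\La$ is a smooth graph.
By Proposition \ref{known}(a), any critical subsolution $u$ is
differentiable everywhere, and $du$ is the smooth section of the level
$\{\mH+V_0=c(V_0)\}$ that corresponds to $\La$.
\end{proof}
Propositions \ref{smooth} and \ref{torus} contradict each other. Hence
$\cU$ is empty, and THEOREM is proved.

\end{document}
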